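\documentclass[onecolumn,draftcls]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\PZK}{\mathsf{PZK}}
\newcommand{\HVPZK}{\mathsf{HVPZK}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\btau}{\bm{\tau}}

\title{Perfect Zero Knowledge Equals Statistical Zero Knowledge under Expected Polynomial-Time Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every problem with a statistical zero-knowledge proof has a perfect zero-knowledge proof in the original sense of Goldwasser, Micali, and Rackoff, where the simulator runs in expected polynomial time. The proof system withstands arbitrary verifiers, has perfect completeness and negligible soundness error, and can be made either public-coin or constant-round. We also obtain perfect zero-knowledge arguments for $\NP$, with an expected polynomial-time prover, from any one-way function.

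Both results come down to making a statistically hiding commitment perfectly hiding. We do so by a convexity argument in the polytope of sender strategies, adapted from recent work on private compression.
\end{abstract}

\section{Introduction}\label{sec:intro}

The class $\SZK$ of problems with statistical zero-knowledge proofs has been the object of a long series of works~\cite{For,AH,Oka,SV,GSV,GV,NV,OV}. They show that it has complete problems, that it is closed under complement, and that it does not depend on whether the verifier is honest or keeps its coins private. No comparable theory has been available for the class $\PZK$ of problems with perfect zero-knowledge proofs.

Both notions are due to Goldwasser, Micali, and Rackoff~\cite{GMR}. A proof is zero-knowledge if a simulator running in expected polynomial time can reproduce the verifier's view without the prover. It is statistical zero-knowledge if the real and simulated views are at negligible distance, and perfect zero-knowledge if they have the same distribution. The question of whether
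\begin{equation}\label{eq:question}
\PZK=\SZK
\end{equation}
has been raised repeatedly since the early years of the subject~\cite{AHrel,Vad,SV}.

The obstacle is that a simulator cannot recognize its own mistakes. However small its error, it may output transcripts that never occur in the real interaction, and an exact simulator must avoid every one of them. Aiello, Bellare, and Venkatesan~\cite{ABV}, and then Sahai and Vadhan~\cite{SV}, showed that every problem in $\SZK$ has a proof whose honest-verifier view can be simulated exactly with $1+o(1)$ bits of help, on average, from an unbounded oracle. Since help is needed in a typical run, replacing the oracle by exhaustive search takes exponential expected time.

In this paper, we prove~\eqref{eq:question} for the definition of~\cite{GMR}. We also show that one-way functions suffice for perfectly hiding commitments, and for perfect zero-knowledge arguments for $\NP$, when the honest sender or prover may run in expected polynomial time.

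The closest recent work points in the opposite direction, and the reason lies in the definition. Much of the later literature, including~\cite{Vad,SV,Gol}, prefers a simulator that has a worst-case polynomial time bound and may declare failure with probability $1/2$. For this \emph{strict} variant, Bouland \emph{et al.}~\cite{BCHTV} showed that perfect zero knowledge is contained in $\PP$, and they gave an oracle relative to which $\SZK$ is not. Their containment runs the simulator inside a $\PP$ machine, which requires the worst-case bound. We do not settle the strict variant, for which equality would imply $\SZK\subseteq\PP$.

Two facts put the use of expected time in perspective. First, it is unavoidable for one of the protocols we construct: outside $\mathsf{BPP}$, no constant-round proof with negligible soundness error has a strict black-box simulator~\cite{BL}. Second, expected time does not by itself erase the gap between the two notions. For non-interactive proofs, the oracle separation of~\cite{BCHTV} extends to expected polynomial-time simulators (Proposition~\ref{prop:ni} in the Appendix).

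Our method comes from source coding. Chandar, Tchamkerten, and Vatedka~\cite{CTV} needed a codeword distribution whose local marginals are exactly private. They could realize an ideal vector of marginals $\phi_I$ only up to a small error $\eta$. They showed that the magnified opposite error can be realized around a reference vector $\phi_U$, which is private but useless for decoding. The error then cancels in the convex combination
\begin{equation}\label{eq:ctv}
\frac{n}{n+1}(\phi_I+\eta)+\frac{1}{n+1}(\phi_U-n\eta).
\end{equation}
Privacy becomes exact, at the price of a small probability of decoding failure.

We apply this idea to the sender of a commitment scheme. What matters here is that an independent coin chooses between the two terms of~\eqref{eq:ctv}, so nobody has to recognize a mistake. Two new requirements arise. The correction must be an interactive strategy that works against all receivers at once, and its weight must be far below the inverse of the exponential time needed to compute it. We meet the first by constructing the reference vector through backward induction. We meet the second by making the error a tensor power, whose size decays exponentially in the number of factors while the correction is computed one factor at a time.

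\subsection*{Related Works}

Perfect zero-knowledge proofs against arbitrary verifiers were known for problems with algebraic or symmetric structure, such as quadratic residuosity~\cite{GMR} and graph isomorphism~\cite{GMW}. Bellare, Micali, and Ostrovsky~\cite{BMO} made such proofs constant-round. Malka~\cite{Mal} showed how certain errors can be shifted from simulation to completeness and soundness, and derived a complete problem for non-interactive perfect zero knowledge.

Naor \emph{et al.}~\cite{NOVY} built perfectly hiding commitments, and perfect zero-knowledge arguments for $\NP$, from one-way permutations. Haitner \emph{et al.}~\cite{HNORV} weakened the assumption to one-way functions but obtained only statistical secrecy. We obtain perfect secrecy from one-way functions. Unlike the senders in these two works, ours has no worst-case polynomial time bound.

Instance-dependent commitments go back to~\cite{BMO,IOS}. Ong and Vadhan~\cite{OV} constructed them for all of $\SZK$ and deduced constant-round statistical zero-knowledge proofs. We use their commitments as a starting point. The outer layer of our protocols is standard, and combines the Hamiltonicity protocol of Blum~\cite{Blum} with the committed challenge of Goldreich and Kahan~\cite{GK}.

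Several tools in our analysis also have antecedents. Amplifying secrecy through parities appears in~\cite{SV,DKS}. Our representation of strategies is the sequence form of game theory~\cite{vS}, and Lemma~\ref{lem:ref} is a variant of the coupling lemmas for interactive systems in~\cite{MPR,LM}. Removing small biases by mixing was used for bounded independence in~\cite{AGM}. Finally, an exhaustive search that is too rare to affect the expected running time is a familiar device in cryptography~\cite{FS} and in exact sampling~\cite{GLMP}.

\subsection*{Paper organization}
Section~\ref{sec:main} gives the definitions and states Theorems~\ref{thm:main} and~\ref{thm:owf}. Section~\ref{sec:scheme} describes the commitment scheme and the protocols, and Section~\ref{sec:poly} introduces the geometric description of senders used to analyze them. Theorem~\ref{thm:main} is derived in Section~\ref{sec:pfmain} from a key proposition, which is proved in Section~\ref{sec:pfprop}. Section~\ref{sec:pfowf} proves Theorem~\ref{thm:owf}, and Section~\ref{sec:concl} lists open questions.

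\section{Main Result}\label{sec:main}

Let $\Pi=(\Pi_Y,\Pi_N)$ be a promise problem, let $x$ be the common input, and let $n=|x|$. Algorithms toss fair coins only. A function is negligible if it is $n^{-\omega(1)}$.

\begin{definition}[Interactive proof]
An \emph{interactive proof} for $\Pi$ consists of a computationally unbounded prover and a probabilistic verifier with worst-case polynomial running time, such that:
\begin{itemize}
\item if $x\in\Pi_Y$, the verifier accepts with probability at least $2/3$;
\item if $x\in\Pi_N$, no prover makes the verifier accept with probability above $1/3$.
\end{itemize}
The proof has \emph{perfect completeness} if the first probability is one. The largest value of the second probability is the \emph{soundness error}. The proof is \emph{public-coin} if the verifier's messages consist of fresh uniform bits. In an \emph{argument}, soundness is required only against provers of polynomial size.
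\end{definition}

\begin{definition}[Perfect zero knowledge~\cite{GMR}]\label{def:pzk}
A proof or argument is \emph{perfect zero-knowledge} if, for every polynomial-time verifier $V^*$, there is a simulator that, on every $x\in\Pi_Y$, runs in expected polynomial time and has output distributed exactly as the view of $V^*$.

It is \emph{black-box} perfect zero-knowledge if a single simulator, given oracle access to $V^*$, does this for every deterministic strategy $V^*$, efficient or not. An oracle call counts as one step, and the polynomial does not depend on $V^*$.
\end{definition}

The black-box property implies the first one, also for verifiers with auxiliary input, since the simulator can draw the verifier's coins and then keep them fixed. As with the simulator for graph isomorphism~\cite{GMW}, the time bound concerns inputs in $\Pi_Y$.

We write $\PZK$ for the class of problems with perfect zero-knowledge proofs, and $\HVPZK$ when only the honest verifier has to be simulated. The class $\SZK$ is obtained by allowing a negligible statistical distance. It is the same for honest and arbitrary verifiers~\cite{GSV}, and for worst-case and expected polynomial-time simulators~\cite{GV}. Hence
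\begin{equation}\label{eq:chain}
\PZK\subseteq\HVPZK\subseteq\SZK .
\end{equation}

Most of our algorithms satisfy a stronger time bound than Definition~\ref{def:pzk} asks for.

\begin{definition}[Polynomial moments]
An algorithm has \emph{polynomial moments} if, for every integer $c\ge1$, there is a polynomial $p_c$ such that its running time $T$ satisfies
\[
\|T\|_c:=(\E\, T^c)^{1/c}\le p_c(n),
\]
whatever the strategy of the party or oracle it interacts with.
\end{definition}

Our main result is that both inclusions in~\eqref{eq:chain} are equalities.

\begin{theorem}\label{thm:main}
We have $\PZK=\SZK$. More precisely, every $\Pi\in\SZK$ has black-box perfect zero-knowledge proofs, with perfect completeness and negligible soundness error, of each of the following two kinds:
\begin{enumerate}
\item[i.] a public-coin proof whose simulator has polynomial moments;
\item[ii.] a proof with a constant number of rounds.
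\end{enumerate}
If in addition $\Pi\in\NP$, then in both cases the prover, given any witness, has polynomial moments.
\end{theorem}

The structure theory of $\SZK$~\cite{Oka,SV} therefore carries over.

\begin{corollary}
The class $\PZK$ equals $\HVPZK$, is closed under complement, and has \textsc{Statistical Difference} as a complete problem.
\end{corollary}

The same construction applies when binding is only computational. Commitment schemes are defined in Section~\ref{sec:base}.

\begin{theorem}\label{thm:owf}
Suppose there is a function that is one-way against circuits of polynomial size. Then:
\begin{enumerate}
\item[i.] there is a perfectly hiding and computationally binding commitment scheme in which honest openings are always valid and the sender has polynomial moments;
\item[ii.] every $\Pi\in\NP$ has a black-box perfect zero-knowledge argument, with perfect completeness and negligible soundness error, in which the simulator and the prover (given any witness) have polynomial moments.
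\end{enumerate}
\end{theorem}

As usual, a party's view contains its coins and the messages it receives. It does not contain the other party's running time.

\section{Proof system}\label{sec:scheme}

We start from a statistically hiding commitment scheme, modify its sender, and use the result in Blum's protocol.

\subsection{Base commitment schemes}\label{sec:base}

In a \emph{commitment scheme}, a sender holding a bit $b$ interacts with a polynomial-time receiver on common input $x$. The interaction produces a transcript $\tau$, and the sender keeps an \emph{opening} $d$. A deterministic polynomial-time test on $(x,\tau,b,d)$ decides whether $d$ is a valid opening of $\tau$ to $b$.

The \emph{hiding error} is the largest statistical distance between the transcripts for $b=0$ and $b=1$, over all receiver strategies. The scheme is \emph{perfectly hiding} if this error is zero. A transcript is \emph{ambiguous} if it has valid openings to both bits. The \emph{binding error} is the largest probability of an ambiguous transcript, over all sender strategies, when the receiver is honest. The scheme is \emph{computationally binding} if every sender of polynomial size has negligible probability of producing valid openings to both bits.

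We speak of a \emph{base scheme} if both parties run in worst-case polynomial time and an honest execution always yields a valid opening. We use two known constructions.

\begin{theorem}[Ong and Vadhan~\cite{OV}]\label{thm:ov}
For every $\Pi\in\SZK$, there is a public-coin, constant-round base scheme whose hiding error is negligible on $\Pi_Y$ and whose binding error is negligible on $\Pi_N$.
\end{theorem}

\begin{theorem}[Haitner \emph{et al.}~\cite{HNORV}]\label{thm:hnorv}
Under the assumption of Theorem~\ref{thm:owf}, there is a computationally binding base scheme, with common input $1^n$, whose hiding error is negligible.
\end{theorem}

By padding, we assume that the number and the lengths of the messages depend only on the common input. A missing or malformed message is read as the all-zero string. We fix a polynomial $\lambda=\lambda(n)\ge n$ that bounds the running times of the base scheme, and hence the length of its transcript and the number of its coins. We set
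\[
k=\lambda^2,\qquad K=2^k .
\]

\subsection{The mixed commitment scheme}\label{sec:mixed}

The receiver runs $k$ independent base receivers in parallel. A valid opening to $b$ consists of bits $b_1,\ldots,b_k$ with $b_1\oplus\cdots\oplus b_k=b$, together with a valid opening of the $i$-th transcript to $b_i$ for every $i$.

The sender uses two \emph{correcting strategies} $Q_0$ and $Q_1$ for a single copy of the base scheme, which are specified in Section~\ref{sec:pfprop}. Before the interaction starts, it chooses one of two branches.
\begin{itemize}
\item \emph{Fast branch}, with probability $K/(K+1)$. Draw $b_1,\ldots,b_k$ uniformly subject to $b_1\oplus\cdots\oplus b_k=b$. In copy $i$, run the base sender on $b_i$. The opening consists of the bits $b_i$ and the $k$ base openings.
\item \emph{Slow branch}, with probability $1/(K+1)$. Draw $a_1,\ldots,a_k$ uniformly subject to $a_1\oplus\cdots\oplus a_k=1-b$. In copy $i$, run $Q_{a_i}$. The opening is the failure symbol $\bot$.
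\end{itemize}
In both branches the copies use independent coins.

Two strings of different parities differ in some position. Therefore, valid openings of a mixed commitment to both bits contain valid openings of some base commitment to both bits.

\subsection{The two protocols}\label{sec:protocols}

Every $\Pi\in\SZK$ has a two-message public-coin proof~\cite{AH,SV}, which may be assumed to have perfect completeness~\cite{FGMSZ}. By the $\NP$-completeness of directed Hamiltonicity, this gives a polynomial-time map from $x$ and a string $\rho\in\{0,1\}^{\poly(n)}$ to a directed graph $G=G_{x,\rho}$ such that:
\begin{itemize}
\item if $x\in\Pi_Y$, then $G$ is Hamiltonian for every $\rho$;
\item if $x\in\Pi_N$, then $G$ is Hamiltonian for at most a fraction $2^{-n}$ of the strings $\rho$.
\end{itemize}
The prover fixes a Hamiltonian cycle $C$ of $G$. If $\Pi\in\NP$, we take $\rho$ to be empty, and $C$ is computed from the witness in polynomial time. Let $v\ge2$ be the number of vertices of $G$. We choose $\lambda$ large enough that $v^2\le\lambda$ always holds, so that a Hamiltonian cycle can be found by exhaustive search in time $2^{O(\lambda)}$.

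A \emph{block of width $s$} consists of three steps.
\begin{enumerate}
\item \emph{Commitment.} For each $j\le s$, the prover draws a uniform permutation $\pi_j$ of the vertices. It commits to all $sv^2$ entries of the adjacency matrices of $\pi_1(G),\ldots,\pi_s(G)$ in parallel, using independent mixed senders.
\item \emph{Challenge.} The verifier provides $e\in\{0,1\}^s$.
\item \emph{Answer.} If $e_j=0$, the prover announces $\pi_j$ and opens the whole $j$-th matrix. If $e_j=1$, it announces the set of arcs $\pi_j(C)$ and opens the corresponding $v$ entries. However, if any opening that it would have to send is $\bot$, it replaces its entire answer by the lexicographically first Hamiltonian cycle of $G$, found by exhaustive search.
\end{enumerate}
The block is passed if the answer is a Hamiltonian cycle of $G$. It is also passed if all the required openings are valid and, for each $j$, they show the matrix of $\pi_j(G)$ when $e_j=0$, and ones along a cycle through all $v$ vertices when $e_j=1$.

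\medskip
\noindent\textbf{Protocol I (public coins).} The verifier sends a uniform $\rho$. The parties run $n$ blocks of width one in sequence, each with a uniform challenge. The verifier accepts if all blocks are passed.

\medskip
\noindent\textbf{Protocol II (constant rounds).} Since $\SZK$ is closed under complement~\cite{Oka,SV}, Theorem~\ref{thm:ov} also applies to $(\Pi_N,\Pi_Y)$. We call the result the \emph{complementary scheme}. It is binding on $\Pi_Y$ and hiding on $\Pi_N$.

The verifier sends a uniform $\rho$, draws a uniform $e\in\{0,1\}^n$, and commits to the bits of $e$ in parallel with the complementary scheme. The parties then run one block of width $n$, in which the verifier provides its challenge by opening these commitments. If one of its openings is invalid, the prover halts. The verifier accepts if the block is passed.

\section{Sender polytope representation}\label{sec:poly}

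\subsection{Definitions and properties}

Fix the common input. A transcript of the base scheme is a string of some fixed length $\ell\le\lambda$, in which the position of a bit determines who sends it. We view the prefixes of transcripts as the nodes of a binary tree with root $\varnothing$. A proper prefix is a \emph{sender node} or a \emph{receiver node} according to who sends the next bit.

\begin{definition}[Sender vector]
The \emph{vector} of a sender strategy is the function $\phi$ on the nodes defined as follows: $\phi(\tau)$ is the probability that the sender emits the sender bits of $\tau$ when it is fed the receiver bits of $\tau$.
\end{definition}

\begin{definition}[$\cP$]
The \emph{sender polytope} $\cP$ is the set of nonnegative functions $\phi$ on the nodes such that $\phi(\varnothing)=1$ and
\begin{equation}\label{eq:cons}
\begin{aligned}
\phi(\tau)&=\phi(\tau0)+\phi(\tau1)&&\text{at every sender node,}\\
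\phi(\tau)&=\phi(\tau0)=\phi(\tau1)&&\text{at every receiver node.}
\end{aligned}
\end{equation}
\end{definition}

We use the following elementary properties.
\begin{enumerate}
\item[i.] The vector of any strategy lies in $\cP$. Conversely, any $\phi\in\cP$ is the vector of the strategy that sends the bit $z$ at node $\tau$ with probability $\phi(\tau z)/\phi(\tau)$. This strategy never reaches a node where $\phi$ vanishes.
\item[ii.] Against a deterministic receiver, a complete transcript $\tau$ has probability $\phi(\tau)$ if its receiver bits agree with the receiver's strategy, and probability zero otherwise. In particular, two senders with the same vector produce the same distribution of transcripts against every receiver.
\item[iii.] A random choice among strategies, made before the interaction, has as its vector the corresponding convex combination.
\item[iv.] If independent strategies with vectors $\phi^{(1)},\ldots,\phi^{(k)}$ run in parallel, the vector of the joint strategy on complete transcripts is the tensor product
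\[
(\phi^{(1)}\otimes\cdots\otimes\phi^{(k)})(\tau_1,\ldots,\tau_k)=\prod_{i=1}^k\phi^{(i)}(\tau_i).
\]
Property ii applies to the joint strategy, so this formula accounts for receivers that correlate the copies.
\end{enumerate}

The next lemma describes the transcripts and the openings together.

\begin{lemma}[Independence]\label{lem:indep}
Suppose the mixed sender has the same vector $\Phi$ for both bits. Let $\bm u\in\{0,1\}^m$ and some side information $Z$ be drawn from any distribution. Let $m$ mixed senders, with fresh independent coins, commit in parallel to $u_1,\ldots,u_m$ against a fixed deterministic receiver. Then the joint transcript $\btau=(\tau_1,\ldots,\tau_m)$ is independent of $(\bm u,Z)$, and its distribution depends only on the receiver. Moreover, given $(\btau,\bm u,Z)$, the openings are independent, and the distribution of the $i$-th depends only on $(\tau_i,u_i)$.
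\end{lemma}

\begin{proof}
Let $\kappa_b(d\mid\tau)$ be the probability that the mixed sender with input $b$ has opening $d$, given that it emits the sender bits of $\tau$ when fed the receiver bits of $\tau$. The joint transcript equals $\btau$ exactly when $\btau$ agrees with the receiver and each sender emits its part of $\btau$. The latter events concern independent coins. Hence
\[
\Pr[\btau,d_1,\ldots,d_m\mid \bm u,Z]
=\mathbf 1\{\btau\text{ agrees with the receiver}\}\prod_{i=1}^m\Phi(\tau_i)\,\kappa_{u_i}(d_i\mid\tau_i),
\]
from which all the claims follow.
\end{proof}

\subsection{The ideal, the reference, and the approximate sender vectors}

Let $\phi_0,\phi_1\in\cP$ be the vectors of the base sender on inputs $0$ and $1$, and write
\begin{equation}\label{eq:mudelta}
\mu=\frac{\phi_0+\phi_1}{2},\qquad \Delta=\frac{\phi_0-\phi_1}{2},\qquad\text{so that}\quad \phi_b=\mu+(-1)^b\Delta .
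\end{equation}
Define $w$ from the leaves up by
\begin{equation}\label{eq:w}
w(\tau)=\begin{cases}
|\Delta(\tau)|&\text{at a leaf,}\\
w(\tau0)+w(\tau1)&\text{at a sender node,}\\
\max\{w(\tau0),w(\tau1)\}&\text{at a receiver node.}
\end{cases}
\end{equation}
Let $\nu\in\cP$ be the vector of the strategy that sends $z$ at node $\tau$ with probability $w(\tau z)/w(\tau)$, or with probability $1/2$ if $w(\tau)=0$. Three vectors for $k$ parallel copies play the roles of those in~\cite{CTV}.
\begin{itemize}
\item The \emph{ideal vector} is $\Phi_I=\mu^{\otimes k}$.
\item The \emph{reference vector} is $\Phi_R=\nu^{\otimes k}$.
\item The \emph{approximate vector} is
\begin{equation}\label{eq:approx}
\Phi_A=\frac{K}{K+1}\,\Phi_I+\frac{1}{K+1}\,\Phi_R .
\end{equation}
\end{itemize}
None of them depends on $b$. The fast branch realizes $\Phi_I$ up to a small error that does depend on $b$. The slow branch will realize $\Phi_R$ with the opposite error, magnified by $K$.

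\begin{example}
Let the base sender emit a single symbol, which is its bit with probability $1/2$ and an erasure otherwise. Listing the symbols in the order $0$, erasure, $1$, we have
\[
\mu=(\tfrac14,\tfrac12,\tfrac14),\qquad \Delta=(\tfrac14,0,-\tfrac14),\qquad \nu=(\tfrac12,0,\tfrac12).
\]
The correcting strategy $Q_a$ will have vector $\nu+2(-1)^a\Delta$, which here means that it sends $a$ in the clear. The fast branch reveals $b$ only when no copy is erased, an event of total probability $1/(K+1)$. The slow branch has the same probability and shows $k$ bits of the wrong parity. A transcript without erasures is thus equally likely to have either parity. If $\nu$ were replaced by the uniform distribution, the vector of $Q_a$ would have a negative entry.
\end{example}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}

The proof rests on the following proposition, which we establish in Section~\ref{sec:pfprop}.

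\begin{proposition}[Perfect hiding]\label{prop:key}
The correcting strategies can be chosen so that the following holds on all inputs for which the base scheme has hiding error at most $1/2$.
\begin{enumerate}
\item[i.] The mixed sender has vector $\Phi_A$ for both values of $b$. In particular, the mixed scheme is perfectly hiding.
\item[ii.] The mixed sender has polynomial moments, even if it is charged $2^{O(\lambda)}$ additional steps whenever it takes the slow branch.
\end{enumerate}
\end{proposition}

Let $\Pi\in\SZK$, and take the base scheme of Theorem~\ref{thm:ov}. The verifier can decide inputs shorter than any fixed constant from a table, without interaction. We may therefore assume that Proposition~\ref{prop:key} applies to every $x\in\Pi_Y$.

Both protocols have perfect completeness. Indeed, for $x\in\Pi_Y$ the graph $G$ is Hamiltonian, an opening from the fast branch is always valid, and a required opening equal to $\bot$ makes the prover send a Hamiltonian cycle of $G$. Protocol~I is public-coin and Protocol~II is constant-round, because the schemes of Theorem~\ref{thm:ov} have both properties. It remains to prove soundness and to construct the simulators.

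\subsection{Soundness}\label{sec:sound}

Let $x\in\Pi_N$ and fix any prover. Let $\mathcal B$ be the event that $G$ is Hamiltonian or that one of the prover's base commitments is ambiguous. For any one base commitment, the prover and the rest of the verifier together form a sender strategy. There are polynomially many base commitments, so $\Pr[\mathcal B]$ is negligible by the union bound.

Outside $\mathcal B$, the prover cannot send a Hamiltonian cycle of $G$, and each matrix entry can be opened to at most one value. Consequently no matrix admits valid answers to both challenge bits, since it would then be the matrix of a Hamiltonian graph isomorphic to $G$. In each block, define $e^*_j=0$ if the $j$-th matrix admits a valid answer to the challenge bit $0$, and $e^*_j=1$ otherwise. The string $e^*$ is determined by the messages that precede the challenge. Outside $\mathcal B$, the block is passed only if $e=e^*$.

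In Protocol~I, the equality $e=e^*$ holds in all $n$ blocks with probability $2^{-n}$.

In Protocol~II, the verifier's choice of $\rho$ and its messages as a receiver do not depend on $e$. Hence $e^*$ can be produced by a receiver strategy for the verifier's $n$ commitments. Let $\varepsilon$ be the hiding error of the complementary scheme, which is negligible on $\Pi_N$. Replacing the committed bits by zeros, one at a time, changes the joint distribution of $(e,e^*)$ by at most $n\varepsilon$ and makes $e^*$ independent of $e$. Thus $\Pr[e=e^*]\le2^{-n}+n\varepsilon$.

In both cases the soundness error is negligible.

\subsection{Simulation of one block}

From now on $x\in\Pi_Y$, and $V^*$ is a deterministic verifier. The graph $G$ is Hamiltonian whichever $\rho$ it sends.

For $e\in\{0,1\}^s$, we define the \emph{$e$-prepared prover}, which does not use $C$. If $e_j=0$, it treats the $j$-th matrix as the honest prover does. If $e_j=1$, it commits to the all-ones matrix, and it draws a uniform directed cycle through all $v$ vertices to announce and open. It answers only the challenge $e$. If a required opening is $\bot$, it follows the same rule as the honest prover.

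\begin{lemma}\label{lem:block}
Fix the messages that precede a block, and let $\btau$ be the transcript of its commitment step.
\begin{enumerate}
\item[i.] The distribution of $\btau$ is the same for the honest prover and for all prepared provers.
\item[ii.] If $\btau$ has positive probability and leads $V^*$ to the challenge $e$, then the conditional distribution of the answer given $\btau$ is the same for the honest prover and for the $e$-prepared prover.
\item[iii.] The prepared provers, and the honest prover given $C$, have polynomial moments. This includes the computation of the answer, and the bounds do not depend on $e$ or on the preceding messages.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:key}, we can apply Lemma~\ref{lem:indep}, with $\bm u$ the committed entries and $Z$ the permutations and cycles drawn by the prover. This gives i, and shows that conditioning on $\btau$ does not change the distribution of $(\bm u,Z)$.

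For ii, consider the announcements, the set $I$ of positions to be opened, and the bits $(u_i)_{i\in I}$. These have the same joint distribution for the two provers. Indeed, different values of $j$ are independent. If $e_j=0$, both provers announce a uniform $\pi_j$ and open the matrix of $\pi_j(G)$. If $e_j=1$, both announce a uniform cycle through all vertices and open only ones. By Lemma~\ref{lem:indep}, the conditional distribution of the openings $(d_i)_{i\in I}$, including any symbols $\bot$, is determined by $\btau$, $I$, and $(u_i)_{i\in I}$. Finally, the answer is the same function of $G$, the announcements, and these openings for both provers.

For iii, the exhaustive search takes $2^{O(\lambda)}$ steps and occurs only if some sender took the slow branch, so it is covered by Proposition~\ref{prop:key}.ii. Uniform permutations and cycles are drawn by rejection sampling, with a geometric number of attempts for each random choice. The running time is thus at most a sum of polynomially many terms with polynomial moments, and Minkowski's inequality applies.
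\end{proof}

Part iii and Minkowski's inequality also prove the claim of Theorem~\ref{thm:main} about the prover when $\Pi\in\NP$.

\subsection{Simulation of Protocol I}\label{sec:sim1}

The simulator obtains $\rho$ from $V^*$ and treats the blocks in order. In a \emph{trial}, it draws a uniform bit $e'$ and runs the $e'$-prepared prover against $V^*$. If the challenge equals $e'$, it answers and keeps the block. Otherwise it rewinds $V^*$ to the start of the block and makes a new trial with fresh coins.

By Lemma~\ref{lem:block}, for every commitment transcript $\btau$ and every answer $\alpha$,
\[
\Pr[\text{a trial succeeds and yields }(\btau,\alpha)]=\tfrac12\Pr[\text{the real block yields }(\btau,\alpha)].
\]
Each trial therefore succeeds with probability exactly $1/2$, and the block that is kept has the real conditional distribution given the preceding messages. By induction on the blocks, the simulation is exact.

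Let $p_c(n)$ bound the $c$-norm of the duration of a trial. The $i$-th trial of a block takes place with probability $2^{1-i}$, and this event is determined before the trial begins. By Minkowski's inequality, the total running time $T$ satisfies
\[
\|T\|_c\le \poly(n)+n\,p_c(n)\sum_{i\ge1}2^{(1-i)/c}.
\]
The simulator thus has polynomial moments, which proves part i of the theorem.

\subsection{Simulation of Protocol II}

The simulator proceeds as follows.
\begin{enumerate}
\item It obtains $\rho$ and acts as the honest receiver in the verifier's commitments. Let $h$ denote the transcript so far.
\item It runs the commitment step as the $0^n$-prepared prover. If $V^*$ does not validly open a challenge, it outputs the transcript and halts. Otherwise, let $e$ be the challenge.
\item It repeatedly rewinds $V^*$ to $h$ and runs the $e$-prepared prover with fresh coins, until $V^*$ validly opens the same challenge $e$. It then answers and outputs this last transcript.
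\end{enumerate}

The prefix $h$ has its real distribution, so we condition on it. Let $q_e$ be the probability that $V^*$ validly opens $e$ in the real interaction. By Lemma~\ref{lem:block}.i, this is also the probability of that event in Step~2, and in each trial of Step~3.

Transcripts without a valid challenge are output in Step~2 with their real probabilities. For each $e$ with $q_e>0$, the simulator enters Step~3 with challenge $e$ with probability $q_e$. By Lemma~\ref{lem:block}.i and~ii, its output then has the real distribution conditioned on the challenge being $e$. Hence the simulation is exact, whether or not the verifier's commitments are ambiguous.

Let $p_1(n)$ bound the expected duration of a trial. Given $h$, the expected time spent in Step~3 is at most
\[
\sum_{e:\,q_e>0}q_e\sum_{i\ge1}(1-q_e)^{i-1}p_1(n)=p_1(n)\,\bigl|\{e:q_e>0\}\bigr|\le p_1(n)\,N(h),
\]
where $N(h)$ is the number of strings to which the verifier's commitments can be validly opened. Let $\beta$ be the binding error of the complementary scheme, which is negligible on $\Pi_Y$. Lemma~\ref{lem:count} in the Appendix gives
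\[
\E\,N(h)\le(1+\beta)^n=O(1).
\]
The expected running time is therefore bounded by a polynomial that does not depend on $V^*$. This proves part ii. Together with~\eqref{eq:chain}, either part gives $\PZK=\SZK$.\hfill$\square$

\section{Proof of Proposition~\ref{prop:key}}\label{sec:pfprop}

For $a\in\{0,1\}$, define
\begin{equation}\label{eq:psi}
\psi_a=\nu+2(-1)^a\Delta .
\end{equation}
We deduce the proposition from three lemmas, whose proofs follow. The first says that $\nu$ has enough room in the polytope to absorb twice the error of the base scheme, in either direction.

\begin{lemma}[Perturbations of the reference]\label{lem:ref}
If the hiding error of the base scheme is at most $1/2$, then $\psi_0,\psi_1\in\cP$.
\end{lemma}

We let $Q_a$ be the strategy with vector $\psi_a$ given by Property~i of Section~\ref{sec:poly}. The second lemma shows that a parity constraint turns an error into its tensor power.

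\begin{lemma}[Parity]\label{lem:parity}
Let $f$ and $g$ be real functions on complete transcripts, and let $a_1,\ldots,a_k$ be uniform bits subject to $a_1\oplus\cdots\oplus a_k=a$. Then
\[
\E\bigotimes_{i=1}^k\bigl(f+(-1)^{a_i}g\bigr)=f^{\otimes k}+(-1)^a g^{\otimes k}.
\]
\end{lemma}

The third lemma bounds the cost of the correction.

\begin{lemma}[Running time]\label{lem:time}
With the above choice of $Q_0$ and $Q_1$, the mixed sender can be implemented exactly with fair coins so that Proposition~\ref{prop:key}.ii holds.
\end{lemma}

Only part i of the proposition remains to be derived. Put $\eta_b=(-1)^b\Delta^{\otimes k}$. By Properties~iii and~iv, equation~\eqref{eq:mudelta}, and Lemma~\ref{lem:parity}, the fast branch has vector
\[
\mu^{\otimes k}+(-1)^b\Delta^{\otimes k}=\Phi_I+\eta_b .
\]
In the same way, by~\eqref{eq:psi}, the slow branch has vector
\[
\nu^{\otimes k}+(-1)^{1-b}(2\Delta)^{\otimes k}=\Phi_R-K\eta_b .
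\]
The mixed sender therefore has vector
\[
\frac{K}{K+1}(\Phi_I+\eta_b)+\frac{1}{K+1}(\Phi_R-K\eta_b)=\Phi_A
\]
for both values of $b$. This is the cancellation~\eqref{eq:ctv}, and perfect hiding follows from Property~ii.

\subsection{Proof of Lemma~\ref{lem:ref}}

By Property~ii, the statistical distance achieved by a deterministic receiver is the sum of $|\Delta(\tau)|$ over the leaves that agree with its strategy. Such a strategy chooses one child at each receiver node, so the recursion~\eqref{eq:w} computes the largest such sum. Hence $w(\varnothing)\le1/2$.

We claim that at every node
\begin{equation}\label{eq:sandwich}
2|\Delta(\tau)|\le 2w(\tau)\le\nu(\tau).
\end{equation}
The function $\Delta$ satisfies the linear constraints~\eqref{eq:cons}. The first inequality thus follows by induction from the leaves, using the triangle inequality at sender nodes.

We prove the second by induction from the root, where it reads $2w(\varnothing)\le1$. Suppose it holds at $\tau$, and let $z\in\{0,1\}$. If $\tau$ is a receiver node, then
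\[
\nu(\tau z)=\nu(\tau)\ge2w(\tau)\ge2w(\tau z).
\]
If $\tau$ is a sender node with $w(\tau)>0$, then
\[
\nu(\tau z)=\nu(\tau)\,\frac{w(\tau z)}{w(\tau)}\ge2w(\tau z).
\]
If $w(\tau)=0$, then $w(\tau z)=0$ and there is nothing to prove.

By~\eqref{eq:sandwich}, the function $\psi_a$ is nonnegative. It satisfies~\eqref{eq:cons} by linearity, and $\psi_a(\varnothing)=1$ because $\Delta(\varnothing)=0$. Hence $\psi_a\in\cP$.\hfill$\square$

\subsection{Proof of Lemma~\ref{lem:parity}}

Expand the product. The term that takes $g$ in the positions of a set $J$, and $f$ elsewhere, has coefficient $\E(-1)^{\sum_{i\in J}a_i}$. This equals $1$ if $J$ is empty, and $(-1)^a$ if $J$ contains all positions. In every other case it vanishes, because any $k-1$ of the bits are independent and uniform.\hfill$\square$

\subsection{Proof of Lemma~\ref{lem:time}}

A coin with a given rational bias can be tossed exactly by comparing a stream of fair bits with the binary expansion of the bias, up to the first disagreement. Whatever the bias, the number of bits examined is geometric with parameter $1/2$.

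The sender tosses one such coin to choose its branch. The fast branch then takes worst-case polynomial time.

In the slow branch, the sender first tabulates $\phi_0$ and $\phi_1$ for a \emph{single} copy of the base scheme. To do so, it enumerates the at most $2^{\lambda+1}$ nodes and the at most $2^\lambda$ coin sequences. It then computes $\Delta$, $w$, $\nu$, $\psi_0$, and $\psi_1$. The values of $\Delta$ and $w$ are multiples of $2^{-\lambda-1}$ in $[-1,1]$, and each value of $\nu$ is a product of at most $\lambda$ ratios of such numbers. All entries are therefore rationals of $O(\lambda^2)$ bits, and the tables are computed exactly in time $2^{O(\lambda)}$. With these tables, running the $k$ correcting strategies takes at most $k\lambda$ biased coins and $2^{O(\lambda)}$ further steps.

Thus, for any receiver, and including the additional charge, the running time satisfies
\[
T\le\poly(\lambda)\sum_{i=0}^{k\lambda}Y_i+2^{O(\lambda)}\,\mathbf 1\{\text{slow branch}\},
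\]
where each $Y_i$ is geometric with parameter $1/2$. The slow branch has probability less than $2^{-\lambda^2}$. Minkowski's inequality gives
\[
\|T\|_c\le\poly(\lambda)\,(k\lambda+1)\,\|Y_0\|_c+2^{O(\lambda)-\lambda^2/c},
\]
and for each fixed $c$ the last term is bounded by a constant.\hfill$\square$

\section{Proof of Theorem~\ref{thm:owf}}\label{sec:pfowf}

Let $F$ be the one-way function, and take the base scheme of Theorem~\ref{thm:hnorv}. By raising the security parameter for the finitely many small values of $n$, we may assume that its hiding error is always at most $1/2$. Proposition~\ref{prop:key} then applies.

\subsection{Commitments}

The mixed scheme is perfectly hiding, but its slow branch has no valid opening. To repair this, the receiver first sends $y=F(r)$ for a uniform $r\in\{0,1\}^n$, and any $n$-bit preimage of $y$ is declared a valid opening to either bit. In the slow branch, the sender looks for a preimage by exhaustive search. One exists whenever the receiver is honest, so honest openings are always valid. The search takes $2^{O(\lambda)}$ steps, so the sender has polynomial moments. The sender's messages do not depend on $y$, so the scheme remains perfectly hiding.

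Suppose a sender of polynomial size opens to both bits with non-negligible probability. Then, with non-negligible probability, it either finds a preimage of $y$ or opens one of the $k$ base commitments to both bits. The first case contradicts the one-wayness of $F$. In the second case, we forward a uniformly chosen copy to an external receiver and simulate the rest. This breaks the binding of the base scheme, with the success probability reduced by a factor of at most $k$. Part i follows.

\subsection{Arguments}

Let $\Pi\in\NP$, and run Protocol~I with $\rho$ empty and with the mixed scheme of Section~\ref{sec:mixed}. The proofs of completeness, of Lemma~\ref{lem:block}, and of the simulation in Section~\ref{sec:sim1} do not use binding, so they apply unchanged.

For soundness, suppose that a prover of polynomial size is accepted with probability at least $1/\poly(n)$ on infinitely many $x\in\Pi_N$. We may assume that it is deterministic. For large $n$ its acceptance probability exceeds $(3/4)^n$. Hence there are a block and a value of the preceding messages given which the block is passed with probability at least $3/4$. We hardwire $x$ and these messages.

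Let $\theta$ be the probability, over the commitment step of this block, that the prover answers both challenges correctly. Then $3/4\le(1+\theta)/2$, so $\theta\ge1/2$. Since $G$ is not Hamiltonian, two correct answers open some matrix entry to both bits, and hence open one of the $kv^2$ base commitments to both bits. We forward a uniformly chosen base commitment to an external receiver, simulate the others, and compute both answers. This breaks binding with probability at least $1/(2kv^2)$, a contradiction. Part ii follows.\hfill$\square$

\section{Concluding remarks}\label{sec:concl}

Under the original definition of zero knowledge, requiring exact simulation does not reduce the set of problems that can be proved. Several questions remain. The main one concerns simulators with a worst-case time bound, for which equality with $\SZK$ would require a non-relativizing proof~\cite{BCHTV}. Likewise, we do not know whether one-way functions give perfectly hiding commitments with a worst-case polynomial-time sender. It would also be interesting to extend the cancellation to quantum zero knowledge, where the rare slow branch would have to be reconciled with coherent rewinding.

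\begin{thebibliography}{99}

\bibitem{For} L.~Fortnow, ``The complexity of perfect zero-knowledge,'' in \emph{Proc. STOC}, 1987.

\bibitem{AH} W.~Aiello and J.~H{\aa}stad, ``Statistical zero-knowledge languages can be recognized in two rounds,'' \emph{J. Comput. Syst. Sci.}, vol.~42, no.~3, 1991.

\bibitem{Oka} T.~Okamoto, ``On relationships between statistical zero-knowledge proofs,'' \emph{J. Comput. Syst. Sci.}, vol.~60, no.~1, 2000.

\bibitem{SV} A.~Sahai and S.~Vadhan, ``A complete problem for statistical zero knowledge,'' \emph{J. ACM}, vol.~50, no.~2, 2003.

\bibitem{GSV} O.~Goldreich, A.~Sahai, and S.~Vadhan, ``Honest-verifier statistical zero-knowledge equals general statistical zero-knowledge,'' in \emph{Proc. STOC}, 1998.

\bibitem{GV} O.~Goldreich and S.~Vadhan, ``Comparing entropies in statistical zero knowledge with applications to the structure of SZK,'' in \emph{Proc. IEEE Conf. Computational Complexity}, 1999.

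\bibitem{NV} M.-H.~Nguyen and S.~Vadhan, ``Zero knowledge with efficient provers,'' in \emph{Proc. STOC}, 2006.

\bibitem{OV} S.~J.~Ong and S.~Vadhan, ``An equivalence between zero knowledge and commitments,'' in \emph{Proc. TCC}, 2008.

\bibitem{GMR} S.~Goldwasser, S.~Micali, and C.~Rackoff, ``The knowledge complexity of interactive proof systems,'' \emph{SIAM J. Comput.}, vol.~18, no.~1, 1989.

\bibitem{AHrel} W.~Aiello and J.~H{\aa}stad, ``Relativized perfect zero knowledge is not BPP,'' \emph{Inf. Comput.}, vol.~93, no.~2, 1991.

\bibitem{Vad} S.~Vadhan, ``A study of statistical zero-knowledge proofs,'' Ph.D. dissertation, MIT, 1999.

\bibitem{ABV} W.~Aiello, M.~Bellare, and R.~Venkatesan, ``Knowledge on the average---perfect, statistical and logarithmic,'' in \emph{Proc. STOC}, 1995.

\bibitem{Gol} O.~Goldreich, \emph{Foundations of Cryptography: Basic Tools}. Cambridge University Press, 2001.

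\bibitem{BCHTV} A.~Bouland, L.~Chen, D.~Holden, J.~Thaler, and P.~N.~Vasudevan, ``On the power of statistical zero knowledge,'' in \emph{Proc. FOCS}, 2017.

\bibitem{BL} B.~Barak and Y.~Lindell, ``Strict polynomial-time in simulation and extraction,'' \emph{SIAM J. Comput.}, vol.~33, no.~4, 2004.

\bibitem{CTV} V.~Chandar, A.~Tchamkerten, and S.~Vatedka, ``Compression with privacy-preserving random access,'' arXiv:2511.14524, 2025.

\bibitem{GMW} O.~Goldreich, S.~Micali, and A.~Wigderson, ``Proofs that yield nothing but their validity or all languages in NP have zero-knowledge proof systems,'' \emph{J. ACM}, vol.~38, no.~3, 1991.

\bibitem{BMO} M.~Bellare, S.~Micali, and R.~Ostrovsky, ``Perfect zero-knowledge in constant rounds,'' in \emph{Proc. STOC}, 1990.

\bibitem{Mal} L.~Malka, ``How to achieve perfect simulation and a complete problem for non-interactive perfect zero-knowledge,'' in \emph{Proc. TCC}, 2008.

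\bibitem{NOVY} M.~Naor, R.~Ostrovsky, R.~Venkatesan, and M.~Yung, ``Perfect zero-knowledge arguments for NP using any one-way permutation,'' \emph{J. Cryptology}, vol.~11, no.~2, 1998.

\bibitem{HNORV} I.~Haitner, M.-H.~Nguyen, S.~J.~Ong, O.~Reingold, and S.~Vadhan, ``Statistically hiding commitments and statistical zero-knowledge arguments from any one-way function,'' \emph{SIAM J. Comput.}, vol.~39, no.~3, 2009.

\bibitem{IOS} T.~Itoh, Y.~Ohta, and H.~Shizuya, ``A language-dependent cryptographic primitive,'' \emph{J. Cryptology}, vol.~10, no.~1, 1997.

\bibitem{Blum} M.~Blum, ``How to prove a theorem so no one else can claim it,'' in \emph{Proc. Int. Congress of Mathematicians}, 1986.

\bibitem{GK} O.~Goldreich and A.~Kahan, ``How to construct constant-round zero-knowledge proof systems for NP,'' \emph{J. Cryptology}, vol.~9, no.~3, 1996.

\bibitem{DKS} I.~Damg{\aa}rd, J.~Kilian, and L.~Salvail, ``On the (im)possibility of basing oblivious transfer and bit commitment on weakened security assumptions,'' in \emph{Proc. EUROCRYPT}, 1999.

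\bibitem{vS} B.~von Stengel, ``Efficient computation of behavior strategies,'' \emph{Games Econ. Behav.}, vol.~14, no.~2, 1996.

\bibitem{MPR} U.~Maurer, K.~Pietrzak, and R.~Renner, ``Indistinguishability amplification,'' in \emph{Proc. CRYPTO}, 2007.

\bibitem{LM} D.~Lanzenberger and U.~Maurer, ``Coupling of random systems,'' in \emph{Proc. TCC}, 2020.

\bibitem{AGM} N.~Alon, O.~Goldreich, and Y.~Mansour, ``Almost $k$-wise independence versus $k$-wise independence,'' \emph{Inf. Process. Lett.}, vol.~88, no.~3, 2003.

\bibitem{FS} U.~Feige and A.~Shamir, ``Zero knowledge proofs of knowledge in two rounds,'' in \emph{Proc. CRYPTO}, 1989.

\bibitem{GLMP} A.~G\"obel, J.~Liu, P.~Manurangsi, and M.~Pappik, ``Perfect sampling from rapid mixing,'' arXiv preprint, 2024.

\bibitem{FGMSZ} M.~F\"urer, O.~Goldreich, Y.~Mansour, M.~Sipser, and S.~Zachos, ``On completeness and soundness in interactive proof systems,'' in \emph{Advances in Computing Research}, vol.~5, 1989.

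\end{thebibliography}

\appendix

\begin{lemma}\label{lem:count}
Consider a public-coin base scheme with binding error $\beta$. Let an arbitrary sender interact with $s$ independent honest receivers in parallel, and let $N$ be the number of strings $e\in\{0,1\}^s$ such that the $j$-th transcript has a valid opening to $e_j$ for every $j$. Then $\E\,N\le(1+\beta)^s$.
\end{lemma}

\begin{proof}
Define $g$ on the transcript tree as follows. At a leaf, $g=2$ if the transcript is ambiguous, and $g=1$ otherwise. At a sender node, $g$ is the maximum of its values at the two children. At a receiver node, it is their average. By backward induction, $g(\varnothing)=1+\beta$.

Reveal the bits of the parallel execution one at a time, in the order in which they are sent, and consider the product of $g$ over the $s$ current prefixes. A sender bit cannot increase this product. A receiver bit is uniform and independent of the past, so it leaves the product unchanged in conditional expectation. The product starts at $(1+\beta)^s$ and ends at a value of at least $N$.
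\end{proof}

Finally, we justify the claim made in Section~\ref{sec:intro} about non-interactive proofs. In such a proof, both parties see a uniform string $\sigma\in\{0,1\}^m$, with $m=\poly(n)$, and the prover sends one message to a deterministic polynomial-time verifier. The completeness and soundness errors are at most $1/3$. The simulator has to reproduce $\sigma$ and the message jointly.

\begin{proposition}\label{prop:ni}
Relative to every oracle, a problem that has a non-interactive perfect zero-knowledge proof with an expected polynomial-time simulator lies in $\PP$. Consequently, relative to some oracle, there is a problem that has a non-interactive statistical zero-knowledge proof but no such perfect one.
\end{proposition}

\begin{proof}
Stop the simulator after ten times the polynomial that bounds its expected running time. Let $p_\sigma$ be the probability that it has by then output an accepting pair with first component $\sigma$, and let
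\[
D=2^{-m}\sum_\sigma(1-2^mp_\sigma)^2=1-2\sum_\sigma p_\sigma+2^m\sum_\sigma p_\sigma^2 .
\]
If $x\in\Pi_Y$, exact simulation gives $0\le2^mp_\sigma\le1$ for every $\sigma$. By completeness and Markov's inequality,
\[
D\le1-\sum_\sigma p_\sigma\le\frac13+\frac1{10}<\frac12 .
\]
If $x\in\Pi_N$, soundness gives $p_\sigma=0$ for at least two thirds of the strings $\sigma$, so $D\ge2/3$.

The sums $\sum_\sigma p_\sigma$ and $\sum_\sigma p_\sigma^2$ are acceptance probabilities of worst-case polynomial-time algorithms, which run the stopped simulator once and twice, respectively. Hence $\frac12-D$, multiplied by a suitable power of two, is a difference of two $\#\mathsf P$ functions, and its sign can be decided in $\PP$. This argument relativizes.

The second claim follows because, relative to some oracle, non-interactive statistical zero knowledge is not contained in $\PP$~\cite{BCHTV}.
\end{proof}

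\end{document}
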